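\documentclass[12pt]{amsart}

\usepackage{amsmath, amsthm, amssymb, amsfonts}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\cA{{\mathcal A}}
\def\eps{\varepsilon}
\def\bt{{\mathbf t}}
\def\bn{{\mathbf n}}
\def\be{{\mathbf e}}
\def\bx{{\mathbf x}}
\newcommand{\nr}[1]{\|#1\|}
\newcommand{\cost}[1]{\|#1\|_{L^1L^2}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\raggedbottom

\title[Anomalous dissipation in the plane]
{Anomalous dissipation in the plane with fixed initial velocity and fixed force}
\author{Claude}
\date{Autonomous unpublished manuscript}


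\begin{abstract}
We construct a smooth initial velocity and an arbitrarily small force in $L^1_tL^2_x$, both independent of viscosity, for which the solutions of the two-dimensional Navier-Stokes equations dissipate a fixed amount of energy along a sequence of viscosities tending to zero. The solutions converge strongly to a weak solution of the Euler equations which loses all of its energy at a single instant. No such example exists with a force that is square integrable in time.
\end{abstract}

\maketitle

\section{Introduction}
\noindent Let $\Omega$ be the plane $\R^2$ or the torus $\T^2=\R^2/(2\pi\Z)^2$. A viscous incompressible fluid in $\Omega$, driven by a body force $f$, obeys the Navier-Stokes equations
\begin{equation*}
(NS)\quad\left\{
\begin{array}{l}
\partial_t v_\nu+v_\nu\cdot\nabla v_\nu-\nu\Delta v_\nu=-\nabla p_\nu+f,\\
\dv v_\nu=0,\qquad v_\nu|_{t=0}=v^0,
\end{array}\right.
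\end{equation*}
and setting $\nu=0$ gives the Euler equations
\begin{equation*}
(E)\quad\left\{
\begin{array}{l}
\partial_t v+v\cdot\nabla v=-\nabla p+f,\\
\dv v=0,\qquad v|_{t=0}=v^0.
\end{array}\right.
\end{equation*}
The natural hypotheses for the energy estimate are $v^0\in L^2$ and $f\in L^1(0,1;L^2)$. Under these hypotheses ($NS$) has a unique solution, with bounds independent of $\nu$. We ask whether, for fixed $v^0$ and $f$, the energy lost to viscosity must disappear with the viscosity, that is, whether
\begin{equation}\label{noanomaly}
\lim_{\nu\to0}\ \nu\int_0^1\!\!\int_\Omega|\nabla v_\nu|^2\,d\bx\,dt=0.
\end{equation}
The failure of (\ref{noanomaly}) is called anomalous dissipation. It is expected of three-dimensional turbulence. In two dimensions the transport of vorticity is believed to prevent it, by sending energy to large scales rather than small ones \cite{Kraichnan}.

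Control of the vorticity is indeed behind the known convergence theorems. Without force, Chemin \cite{Chemin} obtains a rate of convergence in $L^2$ for bounded, decaying vorticity. Cozzi \cite{Cozzi1} removes the decay, proving uniform convergence for short time when velocity and vorticity are bounded, and reaches every finite time in \cite{Cozzi2}. Recent refinements for nondecaying flows are due to Tai and Zheng \cite{TZ} and to Radke \cite{Radke}. For (\ref{noanomaly}) alone much less is needed. It holds for initial vorticity in $L^p$, $p>1$, by Cheskidov, Lopes Filho, Nussenzveig Lopes and Shvydkoy \cite{CLNS}, and for vortex sheets of distinguished sign, by De Rosa and Park \cite{DP}; see also \cite{ELN}. Lanthaler, Mishra and Par\'es-Pulido \cite{LMP} show, with no assumption on the vorticity, that a strong $L^2$ limit of unforced viscous flows conserves energy. Jin, Lanthaler, Lopes Filho and Nussenzveig Lopes \cite{JLLN} extend this to forces that converge strongly in $L^2_tL^2_x$.

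In the opposite direction, anomalous dissipation is easy to produce if the data or the forces oscillate as $\nu\to0$, so that the energy is supplied directly at the viscous scale. Bru\`e and De Lellis \cite{BD} construct it in three dimensions with uniformly H\"older continuous forces; see also \cite{Cheskidov}. Their forces depend on $\nu$, and the energy is dissipated in the third component of the velocity, a passive scalar which has no counterpart in the plane. We know of no earlier two-dimensional example in which the data and the forces are fixed, or even converge strongly in the energy class.

We show here that (\ref{noanomaly}) can fail (see Theorem \ref{main}). The initial velocity is smooth and has norm one. The force does not depend on $\nu$, is as small as we please in $L^1_tL^2_x$, and is bounded in every Sobolev space away from one instant $T_*$. Along a sequence $\nu_n\to0$ the solutions converge strongly to a weak solution of ($E$) whose entire energy is dissipated at time $T_*$. Because the force is small it does almost no work, so it is the nonlinearity that carries the energy of $v^0$ to the viscous scale. The example also shows that $L^2_t$ cannot be replaced by $L^1_t$ in the theorem of \cite{JLLN}. Conversely, (\ref{noanomaly}) holds for smooth data when $f\in L^2_tL^2_x$ (see Proposition \ref{Ltwo}). We do not decide the unforced problem with $v^0\in L^2$, nor the case $f\in L^p_tL^2_x$ with $1<p<2$.

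The proof has two parts. First we build a direct cascade with almost no loss. A linear shear on a strip gives nearly all of its energy to a wave confined to much thinner strips, and on each thin strip the wave turns back into a linear shear. At any level, the shear can instead be turned into a steady wave which viscosity then destroys. Second, we make one force serve infinitely many viscosities. The force that sends the energy from level $n$ to level $n+1$ oscillates so rapidly that the solution with viscosity $\nu_n$ does not feel it and waits at level $n$. The force that destroys level $n$ is applied afterwards, when the solutions with smaller viscosity have already lost their energy.

Several ingredients are borrowed. The amplification of a tilted wave by a shear is the mechanism of Orr \cite{Orr}. Our wave ansatz is that of geometric optics for the Euler equations \cite{FV,LH}, at the large amplitude studied in \cite{Cheverry}, and we use the mean stress of a wave as in convex integration \cite{DS}. Cascades in which each scale amplifies the next appear in \cite{Tao} and, with a force absorbing the errors, in \cite{CM}.

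\section{Some Definitions and Technical Lemmas}
We write $\bx=(x,y)$, $\xi^\perp=(-\xi_2,\xi_1)$ and $\nabla^\perp=(-\partial_y,\partial_x)$. The $L^2$ norm is $\nr{\cdot}$, and $\cost{f}=\int\nr{f(t)}\,dt$, the integral being over the time interval at hand. The unit square $(0,1)^2$ is regarded as a subset of $\Omega$. A field is called \emph{smooth} if it lies in $H^m$ for every $m$.

\begin{definition}
Let $I$ be a compact interval. A force is \emph{regular} on $I$ if it lies in $L^\infty(I;H^m)$ for every $m$. A \emph{path} on $I$ is a divergence-free field in $W^{1,\infty}(I;H^m)$ for every $m$. A regular force $f$ is a \emph{$\nu$-force} of the path $v$ if it differs from $\partial_tv+v\cdot\nabla v-\nu\Delta v$ by a gradient. A $0$-force is also called an \emph{Euler force}.
\end{definition}

Thus a path is the solution of ($NS$), or of ($E$), for its own force and initial value. If several paths have disjoint supports, the sum of their forces is a force of their sum. The endpoints of a path can be moved cheaply.

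\begin{lemma}\label{kick}
Let $v$ be a path on $[t_0,t_1]$ with $\nu$-force $f$, let $w$ be smooth and divergence-free, and let $\delta>0$. There is a path from $w$ to $v(t_1)$ with a $\nu$-force $\tilde f$ such that
\[
\cost{\tilde f-f}\le\nr{w-v(t_0)}+\delta .
\]
The final value of $v$ can be changed in the same way.
\end{lemma}
\begin{proof}
Add $(1-(t-t_0)/\iota)_+\,(w-v(t_0))$ to $v$. The time derivative of this term has $L^1L^2$ norm $\nr{w-v(t_0)}$. The other new terms in the equation are bounded in $L^2$ uniformly in $\iota$ and last for a time $\iota$. Take $\iota$ small.
\end{proof}

All of our paths come from the next lemma, which is proved in the appendix. Let $Q$ be an open rectangle. Let $v$, $A$ and $p$ be $C^\infty$ on $I\times\R^2$ and vanish outside a compact subset of $Q$, with $\dv v=0$, and put $D=\partial_t+v\cdot\nabla$. Let $\varphi$ be a $C^\infty$ function near $\supp A$ which satisfies there
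\[
D\varphi=0,\qquad \xi:=\nabla\varphi\ne0 .
\]
We put $\be=\xi^\perp/|\xi|$.

\begin{lemma}\label{wave}
Fix $\mu\ge0$. For $K\ge1$ and $\vartheta\in\R$ let $\theta=K\varphi+\vartheta$ and
\[
u=v+\nabla^\perp\Big(\frac{A\sin\theta}{K|\xi|}\Big)=v+A\,\be\cos\theta+O(K^{-1}).
\]
Then $u$ has a $(\mu/K^2)$-force, supported in $Q$, of the form
\[
R_0+R_1\,\be\cos\theta+R_2\,\be\cos2\theta+O(K^{-1}),
\]
where the remainders are uniform in $t$, $\bx$ and $\vartheta$, and
\begin{align*}
R_0&=Dv+\tfrac12\dv(A^2\,\be\otimes\be)+\nabla p,\\
R_1&=|\xi|^{-1}D(A|\xi|)+\mu|\xi|^2A,\\
R_2&=\tfrac12A^2\,\be\cdot\nabla\log|\xi| .
\end{align*}
\end{lemma}

We now describe the states through which the cascade passes.

\begin{definition}
For $M\ge2$ let $Q_M=(-M,M)\times(-1,1)$. The \emph{shear block} and the \emph{wave block} of amplitude $a>0$ are the fields equal to
\[
X_a=(ay,\,0),\qquad Y_{a,K,\vartheta}=\big(0,\ a\sqrt{1-y^2}\,\cos(Kx+\vartheta)\big)
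\]
on $Q_M$ and to zero elsewhere. We call $K$ the frequency. An \emph{array} of width $r$ and length $M$ is a finite sum of blocks, each rescaled by $\bx\mapsto\bx/r$ and moved by an isometry, whose rectangles are disjoint and lie in the unit square.
\end{definition}

If $v$ has the $\nu$-force $f$, then $v(t/r,\bx/r)$ has the $r\nu$-force $r^{-1}f(t/r,\bx/r)$. So paths and forces on $[0,T]\times Q_M$ can be copied into the rectangles of an array and added, giving a path on a time interval of length $rT$. If the array has $N$ rectangles, then $4Mr^2N\le1$. This has two consequences.
\begin{itemize}
\item[(S1)] If the field copied into each rectangle has norm at most $\eps\sqrt M$, the sum has norm at most $\eps$.
\item[(S2)] Let the amplitudes lie in a finite set $\cA$, and suppose that each force copied into a rectangle of amplitude $a$ has norm at most $k_a(t)$ at time $t$. Then the sum has $L^1L^2$ norm at most $M^{-1/2}\sum_{a\in\cA}\int_0^Tk_a\,dt$.
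\end{itemize}

\begin{definition}
Let $\alpha\ge0$ be continuous with compact support, and let $(\bt,\bn)$ be an orthonormal basis. Divide the plane into strips of width $2r$ parallel to $\bt$, and let $z\in(-1,1)$ be the affine coordinate across each strip. A \emph{laminate} of profile $\alpha$, width $r$ and wave number $k$ is a field of the form
\[
\alpha(\bx)\sqrt{1-z^2}\,\cos(k\,\bt\cdot\bx+\vartheta)\,\bn ,
\]
where $\vartheta$ is constant on each strip.

A sequence $(w_j)$ of smooth divergence-free fields is \emph{fine} if $\nr{w_j-\sum_l\Lambda_{j,l}}\to0$, where $l$ ranges over a fixed finite set and the $\Lambda_{j,l}$ are laminates of the following kind. Their profiles $\alpha_l$ do not depend on $j$ and are supported in disjoint open rectangles in the unit square. Their width $r_j$ does not depend on $l$, and $r_j\to0$. Their wave numbers satisfy $k_{j,l}r_j\to\infty$.
\end{definition}

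\begin{lemma}\label{tile}
Let $(w_j)$ be fine and let $\delta>0$. There is a finite set $\cA\subset(0,\infty)$ with the following property. For every $M$ and all large $j$ there is an array $Y_j$ of wave blocks, of width $r_j$ and length $M$, with amplitudes in $\cA$, such that $\nr{w_j-Y_j}\le2\delta$. The least frequency in $Y_j$ tends to infinity with $j$.
\end{lemma}
\begin{proof}
Let $\cA$ consist of the positive multiples of $\delta$ not exceeding $\delta+\max_l\sup\alpha_l$. Cut the strips of $\Lambda_{j,l}$ into rectangles of length $2Mr_j$, and keep those which meet $\supp\alpha_l$. For large $j$ all of the rectangles kept are disjoint and lie in the unit square, and on each one $\alpha_l$ is within $\delta$ of a single element of $\cA\cup\{0\}$. Replacing $\alpha_l$ by that element gives an array with frequencies $k_{j,l}r_j$, within $\delta$ of $\sum_l\Lambda_{j,l}$.
\end{proof}

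Finally we fix some cutoffs, with values in $[0,1]$. Given $\eta\in(0,\frac12)$, choose $\zeta_1,\zeta_2\in C_c^\infty(-1,1)$ such that $\zeta_2=1$ for $|y|\le1-\eta$, $\zeta_1=1$ near $\supp\zeta_2$, and $|\zeta_i'|\le C/\eta$. Choose $\chi_1,\chi_2\in C_c^\infty(-M,M)$ such that $\chi_2=1$ for $|x|\le M-1$ and $\chi_1=1$ near $\supp\chi_2$, with derivatives bounded independently of $M$. Set
\begin{equation}\label{cutoffs}
\begin{aligned}
\Psi&=\tfrac12\zeta_1(y)(1-y^2), & Z&=\nabla^\perp(\chi_1(x)\Psi),\\
\Gamma&=\zeta_2(y)^2(1-y^2), & \gamma&=\chi_2(x)\zeta_2(y)\sqrt{1-y^2}.
\end{aligned}
\end{equation}
Then $Z=(y,0)$ near $\supp\gamma$, and $|Z|+|\Psi'|+|\Gamma'|\le C$ with $C$ absolute. We call the part of $Q_M$ where $|x|\ge M-1$ the \emph{ends}, and the part where $|y|\ge1-\eta$ the \emph{edges}. Their areas are $4$ and $4\eta M$. Elsewhere in $Q_M$ we have $Z=X_1$ and $\gamma=\sqrt{1-y^2}$.

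\section{Properties of Solutions to the Forced Fluid Equations}
We recall the classical facts that we use; see \cite{MB,Temam}. For $\nu>0$, divergence-free $v^0\in L^2$ and $f\in L^1(0,1;L^2)$, the system ($NS$) has a unique solution in $L^\infty(0,1;L^2)\cap L^2(0,1;H^1)$. It is continuous in $L^2$ and satisfies
\begin{equation}\label{energy}
\tfrac12\nr{v_\nu(t)}^2+\nu\int_s^t\nr{\nabla v_\nu}^2=\tfrac12\nr{v_\nu(s)}^2+\int_s^t\!\!\int_\Omega f\cdot v_\nu .
\end{equation}
In particular,
\begin{equation}\label{normbound}
\nr{v_\nu(t)}\le\nr{v_\nu(s)}+\int_s^t\nr{f}\qquad\text{for }s\le t.
\end{equation}
If $v^0$ is smooth and $f$ is regular, then ($NS$) and ($E$) have unique global solutions which are paths. For ($E$), (\ref{energy}) holds with $\nu=0$.

Let $u$ be a solution with viscosity $\nu\ge0$ and force $f$ on $[t_0,t_1]$, and let $V$ be a path with Euler force $g$. The energy estimate for $u-V$ gives
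\begin{equation}\label{stability}
\begin{split}
\sup_{[t_0,t_1]}\nr{u-V}\le\big(&\nr{u(t_0)-V(t_0)}+\cost{f-g}\\
&+\nu\cost{\Delta V}\big)\exp\int_{t_0}^{t_1}\|\nabla V\|_{L^\infty}.
\end{split}
\end{equation}
So the vanishing viscosity limit holds for smooth data and regular forces.

The next lemma expresses that a fluid of fixed viscosity does not feel a rapidly oscillating force. For fixed $\nu>0$, $v^0$ and an interval $J\subset(0,1)$, write $\mathcal D(f)=\nu\int_J\nr{\nabla v_\nu}^2dt$.

\begin{lemma}\label{lsc}
Suppose $G_i\rightharpoonup G$ in $L^2(0,1;L^2)$, and let $\delta>0$. There are $\delta'>0$ and $i_0$ such that $\mathcal D(G_i+H)\ge\mathcal D(G)-\delta$ whenever $i\ge i_0$ and $\cost H\le\delta'$.
\end{lemma}
\begin{proof}
Otherwise the inequality fails along a subsequence, for some $H_i$ with $\cost{H_i}\to0$. The solutions with forces $G_i+H_i$ are bounded in $L^\infty L^2\cap L^2H^1$, and their time derivatives are bounded in $L^1H^{-1}$. By the Aubin-Lions-Simon lemma \cite{Simon}, a further subsequence converges weakly in $L^2H^1$ and strongly in $L^2L^2_{loc}$. The limit solves ($NS$) with data $v^0$ and force $G$. By uniqueness and weak lower semicontinuity, $\liminf\mathcal D(G_i+H_i)\ge\mathcal D(G)$, a contradiction.
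\end{proof}

We also record why the force in our example cannot be square integrable in time. The argument is the usual enstrophy estimate.

\begin{prop}\label{Ltwo}
If $v^0\in H^1$ and $f\in L^2(0,1;L^2)$, then \emph{(\ref{noanomaly})} holds.
\end{prop}
\begin{proof}
Given $\delta>0$, write $f=f_1+f_2$ with $f_1\in L^2H^1$ and $\|f_2\|_{L^2L^2}\le\delta$. The vorticity $\omega_\nu=\curl v_\nu$ satisfies
\[
\frac{d}{dt}\nr{\omega_\nu}^2\le\nr{\omega_\nu}^2+\nr{\curl f_1}^2+\frac1{2\nu}\nr{f_2}^2 .
\]
By Gronwall's Lemma, $\limsup_{\nu\to0}\sup_t\nu\nr{\omega_\nu(t)}^2\le2\delta^2$. Since $\nr{\nabla v_\nu}=\nr{\omega_\nu}$ and $\delta$ is arbitrary, the result follows.
\end{proof}

\section{The Main Result and Its Proof}

\begin{theorem}\label{main}
Let $\Omega$ be $\R^2$ or $\T^2$, and let $0<\eps_0<1$. There exist a divergence-free $v^0\in C_c^\infty((0,1)^2)$ with $\nr{v^0}=1$, a force $f$ on $(0,1)\times\Omega$ with $\cost f\le\eps_0$, a time $T_*\in(0,1)$ and a sequence $\nu_n\to0$ with the following properties.
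\begin{itemize}
\item[(i)] The force is regular on every compact subinterval of $[0,1]\setminus\{T_*\}$.
\item[(ii)] The solutions $v_{\nu_n}$ of \emph{($NS$)} converge in $L^2$, uniformly on every such subinterval, to a weak solution $v$ of \emph{($E$)} on $[0,1]$ which is smooth for $t<T_*$.
\item[(iii)] The limit $E_*=\lim_{t\uparrow T_*}\frac12\nr{v(t)}^2$ exists and is at least $\frac12(1-\eps_0)^2$, while $\lim_{t\downarrow T_*}\nr{v(t)}=0$.
\item[(iv)] The measures $\nu_n\nr{\nabla v_{\nu_n}(t)}^2\,dt$ on $[0,1]$ converge weakly to a point mass $E_*$ at $T_*$.
\end{itemize}
In particular,
\[
\lim_{n\to\infty}\nu_n\int_0^1\nr{\nabla v_{\nu_n}}^2\,dt\ \ge\ \tfrac12(1-\eps_0)^2 .
\]
\end{theorem}

\begin{remark}
When $\Omega=\T^2$, the $v_{\nu_n}$ are nondecaying solutions in the plane with bounded initial velocity and vorticity, as in \cite{Cozzi1}. For either domain, (\ref{normbound}) shows that any solution with $f=0$ keeps its norm below $1$, and (\ref{stability}) shows that it dissipates nothing in the limit. The force acts only as a trigger: its total work is at most $\eps_0(1+\eps_0)$.
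\end{remark}

The theorem follows by iterating the next proposition, which describes one level of the cascade.

\begin{prop}\label{step}
There is an absolute constant $C_0\ge1$ with the following property. Let $J=(t^-,t^+)\subset(0,1)$, let $0<\delta<1$, and let $(w_j)$ be a fine sequence with $\nr{w_j}\le2$. Let $j$ be sufficiently large. Suppose that $F$ is a regular force on $[0,1]$ which vanishes on $J$, and that the solution of \emph{($E$)} with force $F$ and smooth data $v^0$ equals $w_j$ at time $t^-$.

Then there exist an open interval $J'$ with $\overline{J'}\subset J$ and $|J'|\le|J|/2$, numbers $\nu\in(0,\delta)$ and $\delta'>0$, and a sequence of regular forces $F_i$, such that:
\begin{itemize}
\item[(a)] $F_i=F$ outside $J$, $F_i=0$ on $J'$, and $\cost{F_i-F}\le C_0\delta$. To the right of $J'$, $F_i$ does not depend on $i$.
\item[(b)] The solutions of \emph{($E$)} with data $v^0$ and forces $F_i$, evaluated at the left endpoint of $J'$, form a fine sequence.
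\item[(c)] If $H$ vanishes outside $J'$ and $\cost H\le\delta'$, then for every $i$ the solution of \emph{($NS$)} with viscosity $\nu$, data $v^0$ and force $F_i+H$ satisfies $\nr{v_\nu(t^+)}^2\le C_0\delta$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
We first exhibit a fine sequence. Take $\alpha\in C_c^\infty((0,1)^2)$ with $\alpha\ge0$ and $\int\alpha^2=3$. Take smooth $2$-periodic functions $\beta_j$ which converge uniformly to the periodic extension of $\sqrt{1-z^2}$. If $k_j\to\infty$ fast enough, the fields $\nabla^\perp(k_j^{-1}\alpha\,\beta_j(jy)\sin k_jx)$ form a fine sequence, and their norms tend to $1$. Divide them by their norms and call the result $w_j$.

Put $J_1=(0,1)$, $F^{(1)}=0$ and $\delta_1=\eps_0/(2C_0)$. Choose $j$ so large that Proposition \ref{step} applies to $J_1$ and $\delta_1$, and put $v^0=w_j$.

Suppose that the proposition has been applied to $J_n=(t_n^-,t_n^+)$, $\delta_n$ and $F^{(n)}$, and has produced $J'$, $\nu_n$, $\delta_n'$ and the forces $F_i$. Put $J_{n+1}=J'$. Let $W_{n+1}$ be the solution of ($E$) on $[t_{n+1}^+,1]$ with force $F_i$ and $W_{n+1}(t_{n+1}^+)=0$. By (a) it does not depend on $i$. Choose $\delta_{n+1}\le\delta_n/2$ so small that
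\begin{equation}\label{deltas}
2C_0\delta_{n+1}\le\delta_n',\qquad 2C_0\delta_{n+1}\exp\int_{t_{n+1}^+}^1\|\nabla W_{n+1}\|_{L^\infty}\le2^{-n-1}.
\end{equation}
By (a) we have $\cost{F_i}\le C_0\sum_{m\le n}\delta_m\le\eps_0$, so the fine sequence in (b) is bounded by $2$. For large $i$ the proposition therefore applies to $J_{n+1}$, $\delta_{n+1}$ and $F^{(n+1)}:=F_i$. This completes the induction.

The intervals $J_n$ shrink to a point $T_*$ which lies in all of them. The forces $F^{(n)}$ converge in $L^1L^2$ to a force $f$ such that
\begin{equation}\label{tail}
f=F^{(n)}\ \text{ outside }J_n,\qquad\int_{J_n}\nr f\le2C_0\delta_n .
\end{equation}
This gives (i) and $\cost f\le\eps_0$. By (\ref{deltas}) and (\ref{tail}), we may take $H=f-F^{(n+1)}$ in (c). Hence the solution with force $f$ satisfies
\begin{equation}\label{gone}
\nr{v_{\nu_n}(t_n^+)}^2\le C_0\delta_n .
\end{equation}

Let $v$ on $[0,T_*)$ be the smooth solution of ($E$) with force $f$. By (\ref{stability}), $v_{\nu_n}\to v$ uniformly on compact subintervals of $[0,T_*)$. Since $|\frac{d}{dt}\nr v|\le\nr f$, the limit $E_*$ exists and is at least $\frac12(1-\eps_0)^2$.

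Next let $n\ge m\ge2$. By (\ref{gone}), (\ref{normbound}) and (\ref{tail}),
\[
\nr{v_{\nu_n}(t_m^+)}\le(C_0\delta_n)^{1/2}+2C_0\delta_m .
\]
We apply (\ref{stability}) with $V=W_m$ and use (\ref{deltas}) to get
\[
\limsup_{n\to\infty}\ \sup_{[t_m^+,1]}\nr{v_{\nu_n}-W_m}\le2^{-m}.
\]
It follows that $v_{\nu_n}$ and $W_m$ converge, uniformly on compact subintervals of $(T_*,1]$, to a common limit $v$. From (\ref{gone}) and (\ref{normbound}) we also have $\nr{v(t)}\le\int_{T_*}^t\nr f$ for $t>T_*$, which completes the proof of (iii). As $\nr{v_{\nu_n}}\le2$, the convergence holds in $L^2((0,1)\times\Omega)$. So $v$ is a weak solution of ($E$), and (ii) is proved.

Finally, $v$ satisfies the inviscid energy balance on compact subintervals of $[0,T_*)$, where it is smooth, and of $(T_*,1]$, where it is the limit of the $W_m$. We pass to the limit in (\ref{energy}) and use (iii). The dissipation on $[s,t]$ then tends to $0$ if $T_*\notin[s,t]$, and to $E_*$ if $s<T_*<t$. This proves (iv).
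\end{proof}

To prove Proposition \ref{step} we need three lemmas on a single block. In each of them, ``sufficiently large'' and ``sufficiently small'' mean in terms of the quantities named earlier in the statement, and all paths and forces are supported in $Q_M$. The first lemma turns a wave into a shear. The second destroys a shear in a time that does not depend on the viscosity.

\begin{lemma}\label{wavetoshear}
Let $a,\eps>0$, and let $T$, $M$ and $K$ be sufficiently large. For every $\vartheta$ there is a path $u$ on $[0,T]$ with an Euler force $f$ such that
\[
\nr{u(0)-Y_{a,K,\vartheta}}+\nr{u(T)-X_a}\le\eps\sqrt M,\qquad\sup_t\nr{f(t)}\le\eps\sqrt M/T .
\]
\end{lemma}

\begin{lemma}\label{destroy}
Let $a,\eps>0$, let $T$ and $M$ be sufficiently large, and let $\nu>0$ be sufficiently small. There is a path $u$ on $[0,T]$ with a $\nu$-force $f$ such that
\[
\nr{u(0)-X_a}+\nr{u(T)}+\cost f\le\eps\sqrt M .
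\]
\end{lemma}

\begin{proof}[Proof of Lemmas \ref{wavetoshear} and \ref{destroy}]
For $\kappa>0$ let $s(t)$ solve
\[
s''=\frac{a^2s}{(1+s^2)^2},\qquad s(0)=0,\quad s'(0)=\kappa ,
\]
and put $S=s'$ and $\lambda=\sqrt{1+s^2}$. Then $S^2=\kappa^2+a^2s^2/\lambda^2$. Hence $\lambda\to\infty$ and $S\to\sqrt{a^2+\kappa^2}$ as $t\to\pm\infty$. With the notation (\ref{cutoffs}), we apply Lemma \ref{wave} to
\[
v=SZ,\qquad\varphi=x-sy,\qquad A=\frac{a\gamma}{\lambda},\qquad p=-\frac{a^2\gamma^2}{2\lambda^4}.
\]
Near $\supp\gamma$ we have $D=\partial_t+Sy\partial_x$, so $D\varphi=0$. Also $|\xi|=\lambda$ and $\be=(s,1)/\lambda$. Therefore $R_2=0$, and outside the ends
\[
R_0=\Big(-S'\Psi'+\frac{a^2s}{2\lambda^4}\Gamma',\ 0\Big),\qquad R_1=\mu a\lambda\gamma .
\]
Off the edges $\Psi'=-y$ and $\Gamma'=-2y$, so $R_0$ vanishes there by the equation for $s$. On the edges, outside the ends, $|R_0|\le Ca^2$. On the ends, $R_0$ and $R_1$ are bounded independently of $M$. Thus on any fixed time interval the force of the resulting path $u$ satisfies
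\begin{equation}\label{Aforce}
\nr{f(t)}\le C\big(a^2\sqrt\eta+\mu a\lambda(t)\big)\sqrt M+C_*+O(K^{-1}),
\end{equation}
with $C$ absolute and $C_*$ independent of $M$ and $K$. Moreover,
\begin{equation}\label{Astates}
\begin{aligned}
\nr{u(0)-Y_{a,K,\vartheta}}&\le C(\kappa+a\sqrt\eta)\sqrt M+C_*+O(K^{-1}),\\
\nr{u(t)-X_a}&\le C\big(|S-a|+a/\lambda+a\sqrt\eta\big)\sqrt M+C_*+O(K^{-1}).
\end{aligned}
\end{equation}
Lemma \ref{wavetoshear} follows on taking $\mu=0$, using the interval $[0,T]$, and choosing in turn $\kappa$ small, $T$ large, $\eta$ small, $M$ large and $K$ large.

For Lemma \ref{destroy} we use the same path on an interval $[-T_1,0]$, with $\vartheta=0$. We choose in turn $\kappa$ small, $T_1$ large, and $\eta$ and $\mu>0$ small. By (\ref{Aforce}) and (\ref{Astates}), we can make $\nr{u(-T_1)-X_a}$ and $\cost f$ at most $\eps\sqrt M/10+C_*+O(K^{-1})$. On $[0,T-T_1]$ we apply Lemma \ref{wave} instead to
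\[
v=0,\qquad\varphi=x,\qquad A=a\gamma\exp(-\mu t),\qquad p=-A^2/2 .
\]
Now $R_1=R_2=0$, and $R_0=(-A\partial_xA,0)$ is supported in the ends. At $t=0$ the two paths differ by $\kappa Z$, and we join them by Lemma \ref{kick}. The final state has norm at most $Ca\exp(-\mu(T-T_1))\sqrt M+O(K^{-1})$. It remains to take $T$ large, then $M$ large, and then $K=\sqrt{\mu/\nu}$ with $\nu$ small, and to shift time by $T_1$.
\end{proof}

The third lemma moves the energy of a shear block to arbitrarily thin strips. It also says that the forces which do this have a weak limit $g$ under which the shear stays where it is. We postpone its proof to the next section.

\begin{lemma}\label{key}
Let $a,\eps>0$ and let $T$ be sufficiently large. There is a constant $L$ such that, for all sufficiently large $M$, there exist on $[0,T]$ a regular force $g$, a path $V$ with Euler force $g_V$, and paths $u_j$ with Euler forces $f_j$ (for large $j$), with the following properties.
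\begin{itemize}
\item[(i)] $\|\nabla V\|_{L^\infty}\le L$, $\cost{g-g_V}\le L$, and $\nr{V(t)-X_a}\le\eps\sqrt M$ for all $t$.
\item[(ii)] $u_j(0)\to V(0)$ in $L^2$, $f_j\rightharpoonup g$ in $L^2(0,T;L^2)$, and $\cost{f_j}\le\eps\sqrt M$.
\item[(iii)] $\nr{u_j(T)-\Lambda_j}\to0$, where $\Lambda_j$ is a laminate of width $1/j$ and wave number $k_j$, with $k_j/j\to\infty$, whose profile is supported in $Q_M$ and does not depend on $j$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{step}]
In this proof $C$ denotes absolute constants. Let $\cA$ be given by Lemma \ref{tile}, and let $\eps=\delta/(1+\#\cA)$. Choose $T$ so large that Lemmas \ref{wavetoshear}, \ref{destroy} and \ref{key} apply for all $a\in\cA$, and let $L$ be the largest of the constants in Lemma \ref{key}. Choose $M$ so large that the three lemmas apply and
\begin{equation}\label{Mchoice}
L\exp(LT)\le\eps\sqrt M .
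\end{equation}
Let $j$ be so large that $\nr{w_j-Y_j}\le2\delta$, that Lemma \ref{wavetoshear} applies to every block of $Y_j$, and that $r=r_j$ satisfies $4rT<|J|$. Let $X$ be the array of shear blocks with the same rectangles and amplitudes as $Y_j$. Put $t_1=t^-+rT$ and $t_2=t^-+2rT$.

\emph{The inviscid flow.} We copy the objects of Lemma \ref{key} into the rectangles of $X$ on the time interval $[t_1,t_2]$, and we denote the sums by $V$, $g_V$, $g$, $u_i$ and $f_i$. By (S1) and (S2), $\nr{V-X}\le\delta$ and $\cost{f_i}\le\delta$. Hence $\cost g\le\delta$.

On $[t^-,t_1]$ we copy the paths of Lemma \ref{wavetoshear} into the rectangles, and we adjust both endpoints by Lemma \ref{kick}. This gives a path from $w_j$ to $V(t_1)$ with an Euler force $h_1$ such that $\cost{h_1}\le C\delta$. By Lemma \ref{kick} again, there are regular forces $H_i$ on $[t_1,t_2]$ with $\cost{H_i}\to0$ such that $f_i+H_i$ drives the Euler flow from $V(t_1)$ to $u_i(t_2)$. By Lemma \ref{key}(iii), the sequence $(u_i(t_2))$ is fine, with widths $r/i$.

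\emph{The viscous flow.} Let $G$ be the force equal to $F$ on $[0,t^-]$, to $h_1$ on $[t^-,t_1]$, to $g$ on $[t_1,t_2]$, and for the moment to zero after $t_2$. Let $U$ be the solution of ($E$) with data $v^0$ and force $G$, so that $U(t_1)=V(t_1)$. On $[t_1,t_2]$ we have $\|\nabla V\|_{L^\infty}\le L/r$. By (\ref{stability}), (S2) and (\ref{Mchoice}),
\[
\nr{U(t_2)-V(t_2)}\le(\#\cA)\,M^{-1/2}L\exp(LT)\le\delta .
\]
By continuity we can choose $t_3\in(t_2,t_2+rT)$ with $\nr{U(t_3)-X}\le3\delta$. We put $J'=(t_2,t_3)$.

Now choose $\nu\in(0,\delta)$ so small that Lemma \ref{destroy} applies with viscosity $\nu/r$ for all $a\in\cA$, and that the solution $u$ of ($NS$) with force $G$ is within $\delta$ of $U$ on $[0,t_3]$. The second requirement can be met by (\ref{stability}). We copy the paths of Lemma \ref{destroy} into the rectangles of $X$ on $[t_3,t_3+rT]$, and we move the initial value to $u(t_3)$ by Lemma \ref{kick}. The resulting path has a $\nu$-force $h_2$ with $\cost{h_2}\le C\delta$, and its final value has norm at most $\delta$.

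We complete the definition of $G$ by setting it equal to $h_2$ on $[t_3,t_3+rT]$, to zero on the rest of $(t_2,t^+)$, and to $F$ after $t^+$. Then $\nr{u(t^-)}\le3$, $\nr{u(t^+)}\le\delta$ and $\int_J\nr G\le C\delta$. In the notation of Lemma \ref{lsc}, the energy identity (\ref{energy}) gives
\begin{equation}\label{DG}
\mathcal D(G)\ge\tfrac12\nr{u(t^-)}^2-C\delta .
\end{equation}

\emph{The common force.} Let $G_i$ be obtained from $G$ by replacing $g$ with $f_i$ on $[t_1,t_2]$, and let $F_i=G_i+H_i$. Properties (a) and (b) hold for large $i$. Since $G_i\rightharpoonup G$ in $L^2L^2$ and $\cost{H_i}\to0$, Lemma \ref{lsc} provides $\delta'\in(0,\delta)$ such that
\[
\mathcal D(F_i+H)\ge\mathcal D(G)-\delta
\]
for all large $i$ and all $H$ as in (c). The solution $v_\nu$ with force $F_i+H$ agrees with $u$ up to time $t^-$, and $\int_J\nr{F_i+H}\le C\delta$. So (\ref{energy}) and (\ref{DG}) yield $\nr{v_\nu(t^+)}^2\le C\delta$. After discarding finitely many $i$, we have (a), (b) and (c).
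\end{proof}

\section{Proof of Lemma \ref{key}}
We first describe the mechanism. We cut $Q_M$ into thin strips which are vertical at time zero, and we place a weak wave on each strip. The shear tilts and lengthens the strips. A small additional flow along each strip keeps the crests of the wave perpendicular to it, so that neighboring strips slide past each other like books on a shelf. As a strip lengthens, so does the wavelength, and since vorticity is transported the wave gains energy. The strips therefore act as springs, and after a quarter of a period they have brought the shear to rest.

Let $T\ge2$, and set
\begin{gather*}
s(t)=\frac{2aT}{\pi}\sin\frac{\pi t}{2T},\qquad S=s',\qquad\lambda=\sqrt{1+s^2},\qquad b^2=\frac{3\pi^2}{8T^2},\\
\bn=\frac{(1,-s)}{\lambda},\qquad\bt=\frac{(s,1)}{\lambda}=\bn^\perp .
\end{gather*}
Then
\begin{equation}\label{osc}
S'=-\tfrac23b^2s,\qquad S(0)=a,\qquad S(T)=0 .
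\end{equation}
Below, $C_a$ denotes constants depending only on $a$, and $C_*$ denotes constants depending only on $a$, $T$ and $\eta$. Note that $b+b^2\lambda\le C_a/T$. Fix a smooth nondecreasing function $\rho$ which vanishes near $(-\infty,0]$ and equals $1$ on $[1,\infty)$.

Put $h=\lambda(T)/j$, and define $z\in[-1,1)$ by $(x-sy)/h\in z+2\Z$. With $D_0=\partial_t+Sy\partial_x$, we have for $|z|<1$
\begin{equation}\label{frame}
D_0z=0,\qquad\nabla z=\frac{\lambda}{h}\,\bn,\qquad\nabla y=\frac{\bt-s\,\bn}{\lambda}.
\end{equation}
We write $O(h^k)$ for $h^k$ times a function of $(h,t,x,y,z)$ which is smooth up to $h=0$. By (\ref{frame}), a spatial derivative lowers $k$ by at most one, while $D_0$ and $\bt\cdot\nabla$ do not lower it.

For $\sigma\in(0,\frac12)$ let $\beta(z)=\zeta(z)\sqrt{1-z^2}$, where $\zeta$ is a cutoff like $\zeta_2$ with $\sigma$ in place of $\eta$. Then $|(z\beta^2)'|\le C$ uniformly in $\sigma$. The terms $O(h^k)$ may depend on $\sigma$ and on all earlier parameters. We define the amplitude and the phase by
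\[
A=b\,\rho(t)\,\lambda\,\gamma(x,y)\,\beta(z),\qquad\varphi=y+h\,\frac{s}{\lambda^2}\,z+\frac{h^2}{2}\,q\,z^2,
\]
where
\[
q(t,y)=\rho(T-t)\,\frac{2y}{3\lambda^4(1-y^2)} .
\]
The phase is smooth near $\supp A$, since $|y|<1$ and $|z|<1$ there. From (\ref{frame}),
\begin{equation}\label{xi}
\begin{gathered}
\xi=\lambda^{-1}\bt+h\lambda qz\,\bn+O(h^2),\qquad|\xi|=\lambda^{-1}+O(h^2),\\
\be\otimes\be=\bn\otimes\bn-h\lambda^2qz\,(\bn\otimes\bt+\bt\otimes\bn)+O(h^2).
\end{gathered}
\end{equation}

We next construct a mean flow which transports $\varphi$ exactly. Regard $\varphi$ as a function of $(h,t,y,z)$. Then $D_0\varphi=\varphi_t$, and $\varphi_t/h$ is smooth up to $h=0$. For any function $P(h,t,y,z)$,
\[
\nabla^\perp(h^2P)\cdot\nabla\varphi=h\,(P_z\varphi_y-P_y\varphi_z).
\]
Since $\varphi_y=1+O(h^2)$ and $\varphi_z=O(h)$, the linear problem
\[
P_z\varphi_y-P_y\varphi_z=-\varphi_t/h,\qquad P|_{z=0}=0,
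\]
can be solved by characteristics when $h$ is small. The solution is smooth in $(h,t,y,z)$ up to $h=0$, for $|z|\le1$ and $y$ in a fixed neighborhood of $\supp\zeta_2$. Multiply $P$ by a cutoff in $(x,y,z)$ which equals $1$ near the support of $\gamma\beta$ and is supported where $|z|<1$ and $Z=(y,0)$. Call the product $P$ again, and let
\[
v=SZ+v_1,\qquad v_1=\nabla^\perp(h^2P)=h\lambda P_z\,\bt+O(h^2).
\]
Then $D\varphi=0$ near $\supp A$. On the supports of $v_1$ and $A$ we have $D=D_0+v_1\cdot\nabla$, and $v_1\cdot\nabla z=O(h)$. So $D$ does not lower the order in $h$ either, and
\begin{equation}\label{Dv}
Dv=S'Z+S^2Z\cdot\nabla Z+O(h).
\end{equation}

We now apply Lemma \ref{wave} with $\mu=0$, $\vartheta=0$ and $p=-\frac12A^2+\frac13b^2\rho^2\gamma^2$, where $\rho$ stands for $\rho(t)$. By (\ref{xi}),
\begin{equation}\label{R12}
R_2=O(h),\qquad R_1=b\lambda\beta\,\big(\rho'\gamma+\rho Sy\,\partial_x\gamma\big)+O(h).
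\end{equation}
To compute $R_0$, we use $\dv(A^2\,\bn\otimes\bn)=\nabla A^2-\bt\,(\bt\cdot\nabla A^2)$. With (\ref{frame}) and (\ref{xi}), this gives
\[
\dv(A^2\,\be\otimes\be)=\nabla A^2-\big(\bt\cdot\nabla A^2+\lambda^3q\,\partial_z(zA^2)\big)\,\bt+O(h).
\]
Combining this with (\ref{Dv}), we obtain $R_0=\bar R+O(h)$, where
\begin{equation}\label{R0}
\begin{split}
\bar R={}&S'Z+S^2Z\cdot\nabla Z+\tfrac13b^2\rho^2\,\nabla\gamma^2\\
&-\tfrac12b^2\rho^2\Big[\beta^2\,(s\partial_x+\partial_y)\gamma^2+\lambda^4q\,\gamma^2\,(z\beta^2)'\Big]\,(s,1).
\end{split}
\end{equation}

Suppose that $\bx$ lies outside the ends and the edges, that $|z|<1-\sigma$, and that $1\le t\le T-1$. Then the bracket in (\ref{R0}) equals
\[
-2y(1-z^2)+\tfrac23\,y\,(1-3z^2)=-\tfrac43\,y .
\]
The coefficient $q$ was chosen to make this independent of $z$. By (\ref{osc}),
\[
\bar R=(S'y,0)-\tfrac23b^2(0,y)+\tfrac23b^2y\,(s,1)=0 .
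\]
Everywhere else outside the ends we have $|\bar R|\le C_a/T$, because $\lambda^4|q|\gamma^2\le1$ and $Z\cdot\nabla Z=0$ there. On the ends, $|\bar R|\le C_*$. The set where $|z|\ge1-\sigma$ has area at most $C\sigma M$ in $Q_M$. In (\ref{R12}), the term with $\rho'$ is bounded by $C_a/T$ and vanishes for $t\ge1$, while the term with $\partial_x\gamma$ is supported in the ends. Altogether,
\begin{equation}\label{Bcost}
\begin{split}
\cost{R_0}+\cost{R_1}+\cost{R_2}\le{}& C_a\big(\sqrt\eta+\sqrt\sigma+T^{-1}\big)\sqrt M\\
&+C_*+O(h).
\end{split}
\end{equation}
We choose $\eta$ small in terms of $a$ and $\eps$, and take $T$ and then $M$ large, so that $C_a(\sqrt\eta+T^{-1})\sqrt M+C_*\le\eps\sqrt M/2$.

Now let $j\to\infty$, so that $h\to0$. Let $\sigma=\sigma_j\to0$ so slowly that all of the terms $O(h)$ above still tend to zero uniformly. Then $R_0$, $R_1$ and $R_2$ are bounded uniformly in $j$. For fixed $j$, the terms $R_1\be\cos K\varphi$ and $R_2\be\cos2K\varphi$ tend weakly to zero as $K\to\infty$, because $\nabla\varphi\ne0$. The weak topology is metrizable on bounded subsets of $L^2L^2$. So we can choose $K=K_j\ge j^2$ so large that these terms tend weakly to zero as $j\to\infty$, and the remainders $O(K^{-1})$ tend to zero uniformly. Let $u_j$ and $f_j$ be the resulting path and force. By (\ref{Bcost}), $\cost{f_j}\le\eps\sqrt M$ for large $j$.

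The weak limit of $f_j$ is that of $\bar R$. As $j\to\infty$, the functions $\beta^2$ and $(z\beta^2)'$ converge boundedly on $(-1,1)$ to $1-z^2$ and $1-3z^2$, whose averages are $\frac23$ and $0$. Averaging (\ref{R0}) over the fast variable $z$, we find $f_j\rightharpoonup g$, where
\[
g=S'Z+S^2Z\cdot\nabla Z+\tfrac13b^2\rho^2\Big[\nabla\gamma^2-(s,1)\,(s\partial_x+\partial_y)\gamma^2\Big].
\]
This force is regular. Outside the ends it is a horizontal shear:
\[
g=\nabla^\perp\Theta,\qquad\Theta(t,y)=S'\Psi+\tfrac13b^2\rho^2s\,\Gamma .
\]
We define
\[
V(t)=aZ+\nabla^\perp\Big(\chi_1(x)\int_0^t\Theta(t',y)\,dt'\Big),\qquad g_V=\partial_tV+V\cdot\nabla V .
\]
Outside the ends $V$ is a shear flow, so $g_V=g$ there. Hence $\|\nabla V\|_{L^\infty}$ and $\cost{g-g_V}$ are bounded by a constant $L=C_*$ which does not depend on $M$. Next, $|\partial_y\Theta|\le C_a/T$, and by (\ref{osc}) $\Theta$ vanishes when $t\ge1$ and $|y|\le1-\eta$. Therefore
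\[
\nr{V(t)-X_a}\le C_a\big(\sqrt\eta+T^{-1}\big)\sqrt M+C_* ,
\]
and we may assume that $\eta$, $T$ and $M$ were chosen to make this at most $\eps\sqrt M$. This proves (i). Since $A=0$ at $t=0$, we have $u_j(0)=aZ+v_1(0)\to V(0)$, which completes the proof of (ii).

Finally, at $t=T$ we have $S=0$, $q=0$ and $\rho=1$. The strips have width $2h/\lambda(T)=2/j$. On each of them $\varphi=\bt\cdot\bx/\lambda+\text{const}$ and $\be=-\bn$. Thus, up to a term tending to zero in $L^2$, $u_j(T)$ is a laminate of profile $b\lambda(T)\gamma$, width $1/j$ and wave number $K_j/\lambda(T)$. This proves (iii), and the proof of Lemma \ref{key} is complete. \qed

\section{Appendix}
Here we prove Lemma \ref{wave}. Put $c=A/|\xi|$ and $W=c\,\xi^\perp=A\be$. Then $u=v+w$, where
\[
w=W\cos\theta+K^{-1}\nabla^\perp c\,\sin\theta .
\]
With $\nu=\mu/K^2$, the expression to be computed is
\[
Dv+(Dw+w\cdot\nabla v)+w\cdot\nabla w-\nu\Delta u .
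\]
If $d$ is a smooth function supported in $\supp A$ and $l\in\{1,2\}$, then
\[
d\,\xi\cos l\theta=\nabla\Big(\frac{d\sin l\theta}{lK}\Big)+O(K^{-1}).
\]
So in the oscillatory terms we need only keep the component along $\be$.

We begin with the linear terms. Since $D\varphi=0$ and $\dv v=0$, we have $D\xi^\perp=\xi^\perp\cdot\nabla v$. Hence
\[
Dw+w\cdot\nabla v=\big((Dc)\,\xi^\perp+2c\,D\xi^\perp\big)\cos\theta+O(K^{-1}).
\]
The component of the coefficient along $\be$ is
\[
|\xi|\,Dc+2c\,D|\xi|=|\xi|^{-1}D(A|\xi|).
\]
Also $-\nu\Delta u=\mu|\xi|^2A\,\be\cos\theta+O(K^{-1})$. These two terms make up $R_1$.

For the quadratic term, note that $W\cdot\xi=0$ and $\dv W=\xi^\perp\cdot\nabla c=-\xi\cdot\nabla^\perp c$. It follows that $w\cdot\nabla\theta=-(\dv W)\sin\theta$, which is bounded uniformly in $K$. Therefore
\begin{align*}
w\cdot\nabla w&=(W\cdot\nabla W)\cos^2\theta+(\dv W)\,W\sin^2\theta+O(K^{-1})\\
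&=\tfrac12\dv(W\otimes W)+\tfrac12\big(W\cdot\nabla W-(\dv W)W\big)\cos2\theta+O(K^{-1}).
\end{align*}
The first term, together with $Dv$ and the gradient $\nabla p$, gives $R_0$. The component along $\be$ of the coefficient of $\cos2\theta$ is
\[
\tfrac12\big(A\,\be\cdot\nabla A-A|\xi|\,\be\cdot\nabla c\big)=\tfrac12A^2\,\be\cdot\nabla\log|\xi|=R_2 .
\]
Every remainder is $K^{-1}$ times a sum of products of sines and cosines of $\theta$, nonpositive powers of $K$, and fixed smooth functions supported in $Q$. The remainders are therefore uniform in $t$, $\bx$ and $\vartheta$. This completes the proof of Lemma \ref{wave}. \qed

\end{document}
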